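\documentclass{amsart}
\calclayout
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Star}{Star}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\init}{in}

\begin{document}

\title[A $g$-theorem for simplicial maps]{A $g$-theorem for simplicial maps and monotonicity of $g$-vectors under subdivision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs of face vectors of simplicial spheres $\Delta$ and $\Delta'$ that admit a simplicial map $\Delta' \to \Delta$ of odd degree. The $g$-theorem is the case where $\Delta$ is the boundary of a simplex. As applications, we show that no subdivision of a sphere decreases any entry of its $g$-vector, and that the change in the $h$-vector of a closed manifold under any subdivision is symmetric and unimodal. The subdivisions need not be regular, geometric, or quasi-geometric.
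\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the way the face numbers of a simplicial sphere change under subdivision and, more generally, the way the face numbers of two spheres are related when one maps onto the other. The answer is a relative form of the $g$-theorem. Homology is always taken with coefficients in $\F_2$, so every triangulated sphere is a homology sphere. Section~\ref{ss:maps} contains the definitions.

Fix $d \geq 2$, and let $\Delta$ be a homology sphere of dimension $d-1$ with $h$-vector $(h_0, \ldots, h_d)$. Its face numbers determine, and are determined by, the \emph{$g$-vector}
\[
g(\Delta) := (g_0, \ldots, g_{\lfloor d/2 \rfloor}), \quad \quad \mbox{ where } \ g_0 := 1 \ \mbox{ and } \ g_i := h_i - h_{i-1}.
\]
A \emph{multicomplex} is a finite nonempty set of monomials that is closed under taking divisors. According to the $g$-theorem, a sequence is the $g$-vector of a homology sphere exactly when it counts the monomials of each degree in a multicomplex. This is due to Billera--Lee and Stanley for polytopes \cite{BL, Stanley80}, and to Adiprasito and Papadakis--Petrotou for spheres \cite{Adiprasito, PP}; see also \cite{APP, KX}. The following is the corresponding condition on two sequences.

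\begin{definition}
Two sequences $g$ and $g'$, indexed by $0 \leq i \leq \lfloor d/2 \rfloor$, form an \emph{$M$-pair} $(g,g')$ if there is a multicomplex in variables $y_1, \ldots, y_n, \xi_1, \ldots, \xi_r$ that, for each such $i$, has $g'_i$ monomials of degree $i$, of which exactly $g_i$ involve only $y_1, \ldots, y_n$.
\end{definition}

\noindent In an $M$-pair we have $g'_i \geq g_i$ for all $i$. Moreover, if $g'_i = g_i$ for some $i \geq 1$, then $g'_j = g_j$ for all $j \geq i$.

\begin{theorem}\label{thm:pairs}
For sequences $g$ and $g'$ indexed by $0 \leq i \leq \lfloor d/2 \rfloor$, the following are equivalent.
\begin{enumerate}
\item There is a simplicial map $\Delta' \to \Delta$ of odd degree between homology spheres of dimension $d-1$ with $g(\Delta) = g$ and $g(\Delta') = g'$.
\item There is a simplicial map $\Delta' \to \Delta$ of degree one between PL spheres of dimension $d-1$ with $g(\Delta) = g$ and $g(\Delta') = g'$.
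\item The pair $(g,g')$ is an $M$-pair.
\end{enumerate}
\end{theorem}

\noindent Every homology sphere maps with odd degree to the boundary of a $d$-simplex: keep the vertices of one facet and identify all the others. Since the boundary of a simplex has $g$-vector $(1,0,\ldots,0)$, Theorem~\ref{thm:pairs} contains the $g$-theorem.

The inequality $g' \geq g$ extends to manifolds. For a closed connected homology manifold $\Delta$ with reduced Betti numbers $\beta_j$, let
\[
b_i := \sum_{j=1}^{i} (-1)^{i-j} \beta_{j-1} \quad \mbox{ and } \quad \widetilde g_i(\Delta) := g_i(\Delta) - \binom{d+1}{i} b_i.
\]
These are the corrected $g$-numbers of Murai and Nevo \cite{MN}.

\begin{theorem}\label{thm:manifolds}
Let $\Delta' \to \Delta$ be a simplicial map of odd degree between closed connected homology manifolds of dimension $d-1$. Then $\widetilde g_i(\Delta') \geq \widetilde g_i(\Delta)$ for $0 \leq i \leq d/2$.
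\end{theorem}

Our motivation comes from the theory of local $h$-vectors. If $\Delta'$ is a subdivision of a pure complex $\Delta$, and $\Delta'_F$ is the induced triangulation of a face $F$, then
\begin{equation}\label{eq:local}
h(\Delta'; t) - h(\Delta; t) = \sum_{\emptyset \neq F \in \Delta} \ell(\Delta'_F; t) \, h(\lk_\Delta(F); t),
\end{equation}
where $\ell$ is the local $h$-polynomial \cite[Theorem~3.2]{Stanley92}. For quasi-geometric subdivisions, Stanley realized $\ell$ as the Hilbert series of the local face module, and he deduced that the $h$-vector of a Cohen--Macaulay complex increases \cite[Theorem~4.10]{Stanley92}. Larson, Payne, and Stapledon constructed maps between local face modules and obtained a further monotonicity theorem \cite[Theorems~1.4 and 1.6]{LPS}.

To compare $g$-vectors by means of \eqref{eq:local}, one needs the local $h$-vectors to be unimodal. Stanley proved this for regular triangulations and conjectured it for quasi-geometric ones \cite[Theorem~5.2 and Conjecture~5.4]{Stanley92}. Athanasiadis disproved the conjecture and asked whether unimodality holds in the geometric or vertex-induced case \cite[Example~3.4 and Question~3.5]{Athanasiadis12}. In that case, Larson and Stapledon proved the inequality $\ell_1 \leq \ell_2$. They also showed that local face modules can fail the weak Lefschetz property in characteristic $2$, which obstructs a direct use of the methods of \cite{PP}; see \cite{LS}. Our first application establishes the global statement that local unimodality would imply. It holds for all subdivisions, including those for which local unimodality is false.

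\begin{theorem}\label{thm:subdivision}
Let $\Delta'$ be a topological subdivision of a closed connected homology manifold $\Delta$. Then $h(\Delta') - h(\Delta)$ is non-negative, symmetric, and unimodal. If $\Delta$ is a homology sphere, then $(g(\Delta), g(\Delta'))$ is an $M$-pair; in particular, $g(\Delta') \geq g(\Delta)$ in every coordinate.
\end{theorem}

The second application is to local $h$-vectors themselves.

\begin{corollary}\label{cor:local}
Let $\Gamma$ and $\Gamma'$ be topological triangulations of a simplex that agree over its boundary. Suppose there is a simplicial map $\Gamma' \to \Gamma$ that is the identity on the boundary, as happens when $\Gamma'$ is a topological subdivision of $\Gamma$ that is trivial over $\partial \Gamma$. Then $\ell(\Gamma') - \ell(\Gamma)$ is non-negative, symmetric, and unimodal.
\end{corollary}

We briefly describe the proof. A simplicial map gives a pullback map of face rings. However, as soon as one facet is collapsed, the pullback of a linear system of parameters (l.s.o.p.) is no longer an l.s.o.p., so there is no useful map of Artinian reductions. We therefore let a generic l.s.o.p.\ for $\Delta'$ tend to the pullback of a generic l.s.o.p.\ for $\Delta$. The difficulty is that the inverse of the Lefschetz map may acquire poles in this limit. We control them with the characteristic $2$ identity of Papadakis--Petrotou and Karu--Xiao, in the form given in \cite{KLS}. This identity is normally used to show that a functional killed by the Lefschetz element is zero. We apply it to an inhomogeneous equation, where it shows that the order $N$ of a possible pole satisfies $2N \leq N$; see Lemma~\ref{lem:bounded}. The resulting algebraic statement is Theorem~\ref{thm:degeneration}.

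\begin{remark}
Some cases of the inequality $g(\Delta') \geq g(\Delta)$ follow from earlier work. If each $\Delta'_F$ is a regular triangulation, one can combine \eqref{eq:local} with Stanley's theorem and the $g$-theorem. If $\Delta$ is obtained from $\Delta'$ by contracting an edge $e$ that satisfies the link condition, then $h(\Delta';t) - h(\Delta;t) = t \, h(\lk_{\Delta'}(e);t)$ \cite{Nevo}. If $\Delta$ is the suspension of an induced vertex link of $\Delta'$, the inequality is the Lefschetz theorem for balls with induced boundary; see \cite{AY}. We are not aware of an earlier proof for all geometric subdivisions, even when $\Delta$ is the boundary of a polytope. The idea of letting two vertices collide goes back to vertex splitting in rigidity theory \cite{Whiteley}; see \cite{Murai} for an algebraic counterpart.
\end{remark}

\begin{remark}
We do not answer the question of Athanasiadis. Theorem~\ref{thm:subdivision} concerns the sum in \eqref{eq:local}, not its individual terms.
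\end{remark}

The following example shows what the theorems say in the first interesting dimension.

\begin{example}
Let $d = 4$. Then $((1,g_1,g_2), (1,g'_1,g'_2))$ is an $M$-pair if and only if
\[
0 \leq g_1 \leq g'_1, \quad \quad 0 \leq g_2 \leq \binom{g_1+1}{2}, \quad \quad 0 \leq g'_2 - g_2 \leq \binom{g'_1+1}{2} - \binom{g_1+1}{2}.
\]
The inequality $g_2' \geq g_2$ says that, if a $3$-sphere $\Delta'$ maps with odd degree to $\Delta$ and has $r$ more vertices, then it has at least $4r$ more edges.

Now let $T$ be a triangle in a $3$-sphere $\Delta$, and let $F_1$ and $F_2$ be the facets containing it. Let $\Delta'$ be the stellar subdivision at $F_2$, with new vertex $p$. We regard $\Delta'$ as a subdivision of $\Delta$ in an unusual way. We let $\Delta'_T$ be the cone from $p$ over $\partial T$, we let $\Delta'_{F_1}$ have facets $F_1$ and $T \cup \{p\}$, and we let $\Delta'_{F_2}$ consist of the three other tetrahedra containing $p$. The triangulation $\Delta'_{F_1}$ is an example of Chan \cite[Remark~2.7]{Athanasiadis16}, and it is not quasi-geometric. The nonzero local $h$-polynomials in \eqref{eq:local} are $\ell(\Delta'_T; t) = t + t^2$ and $\ell(\Delta'_{F_1}; t) = -t^2$, so
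\[
h(\Delta';t) - h(\Delta;t) = (t+t^2)(1+t) - t^2 = t + t^2 + t^3.
\]
One term is negative, and it is exactly as large as Theorem~\ref{thm:subdivision} permits.
\end{example}

\section{Preliminaries}

Here we fix terminology and state the results from the literature on which the proofs depend. Our general reference for face rings, $h$-vectors, and shellings is \cite{Stanley96}.

\subsection{Maps and subdivisions}\label{ss:maps}

A pure simplicial complex $\Delta$ of dimension $d-1$ is a \emph{closed homology manifold} if the link of each nonempty face $F$ has the homology of a sphere of dimension $d - 1 - |F|$. It is a \emph{homology sphere} if this also holds for $F = \emptyset$. Both properties depend only on the underlying topological space. From now on, \emph{manifold} means closed connected homology manifold of dimension $d-1$. The sum of the facets of a manifold is its only nonzero cycle of top dimension.

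A \emph{simplicial map} $f \colon \Delta' \to \Delta$ is a map of vertex sets that takes faces to faces; it need not be injective on faces. If $\Delta$ and $\Delta'$ are manifolds, then the parity of the number of facets of $\Delta'$ that map onto a given facet $F$ of $\Delta$ is independent of $F$. We say that $f$ has \emph{odd degree} if this number is odd.

A \emph{topological subdivision} of $\Delta$ is a simplicial complex $\Delta'$ with a map $\sigma \colon \Delta' \to \Delta$ such that, for each $F \in \Delta$, the set $\Delta'_F := \sigma^{-1}(2^F)$ is a subcomplex homeomorphic to a ball of dimension $|F|-1$, with set of interior faces $\sigma^{-1}(F)$ \cite[Section~2]{Stanley92}. These balls form a regular cell complex with the same face poset as $\Delta$, so $\Delta'$ is homeomorphic to $\Delta$. A topological subdivision $\Gamma$ of a simplex $2^V$ is called a \emph{topological triangulation}, and its \emph{local $h$-polynomial} is
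\begin{equation}\label{eq:localh}
\ell(\Gamma; t) := \sum_{U \subset V} (-1)^{|V| - |U|} h(\Gamma_U; t).
\end{equation}
We pass from subdivisions to maps by means of Sperner's lemma.

\begin{lemma}\label{lem:sperner}
Let $\sigma \colon \Delta' \to \Delta$ be a topological subdivision. For each vertex $v$ of $\Delta'$, choose a vertex $f(v) \in \sigma(\{v\})$. Then $f$ is a simplicial map. If $\Delta$ is a manifold, then $f$ has odd degree.
\end{lemma}

\begin{proof}
We have $f(G) \subset \sigma(G)$ for each face $G$, so $f$ is simplicial. For a nonempty face $F$ of $\Delta$, let $c_F$ be the sum of the facets of $\Delta'_F$. Then $f_* c_F$ is either $0$ or $F$, and it is $F$ when $|F| = 1$. For $|F| \geq 2$ we have $\partial c_F = \sum_{w \in F} c_{F \smallsetminus w}$. By induction, $\partial f_* c_F = \partial F \neq 0$, and hence $f_* c_F = F$. Now sum over the facets of $\Delta$.
\end{proof}

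\subsection{Face rings and the degree map}\label{ss:degree}

Let $\Delta$ be a manifold with vertex set $W$. Let $K$ be a field of characteristic $2$, and let $a_{i,w} \in K$, for $0 \leq i \leq d$ and $w \in W$, be algebraically independent over $\F_2$. Let $S := K[x_w : w \in W]$, write $x^F := \prod_{w \in F} x_w$, and let $I_\Delta \subset S$ be the ideal generated by the $x^F$ with $F \notin \Delta$. We set
\[
\theta_i := \sum_{w \in W} a_{i,w} x_w \quad \mbox{ and } \quad A(\Delta) := S/(I_\Delta + (\theta_1, \ldots, \theta_d)).
\]
Thus $\theta_1, \ldots, \theta_d$ is an l.s.o.p., and $\theta_0$ is an additional generic linear form. All constructions in this subsection and in Section~\ref{sec:stress} commute with extension of the field $K$.

The space $A(\Delta)_d$ is one-dimensional. There is an isomorphism $\deg \colon A(\Delta)_d \to K$ such that
\[
\deg(x^F) = 1/[F], \quad \mbox{ where } \ [F] := \det(a_{i,w})_{1 \leq i \leq d, \, w \in F},
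\]
for every facet $F$ \cite[Section~2]{KX}. Let $r_j(\Delta)$ be the rank of the pairing $(p,q) \mapsto \deg(pq)$ between $A(\Delta)_j$ and $A(\Delta)_{d-j}$, so that $r_j(\Delta) = r_{d-j}(\Delta)$. If $\Delta$ is a homology sphere, then $A(\Delta)$ is Gorenstein, the pairing is perfect, and $r_j(\Delta) = h_j(\Delta)$. The general case is described by theorems of Schenzel and of Novik and Swartz.

\begin{theorem}[\cite{Schenzel, NS}]\label{thm:NS}
For a manifold $\Delta$, we have
\[
\dim A(\Delta)_j = h_j(\Delta) + \binom{d}{j} b_{j-1} \ \mbox{ for } 1 \leq j \leq d, \quad \quad r_j(\Delta) = \dim A(\Delta)_j - \binom{d}{j} \beta_{j-1} \ \mbox{ for } 1 \leq j < d.
\]
\end{theorem}

\noindent Since $b_j + b_{j-1} = \beta_{j-1}$, it follows that $r_j(\Delta) = h_j(\Delta) - \binom{d}{j} b_j$ for $0 \leq j < d$.

Given a $K$-linear functional $\omega$ on $S_j$, we define a $K$-linear functional $\omega^{[2]}$ on $S_{2j}$ by its values on monomials:
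\[
\omega^{[2]}(m^2) := \omega(m)^2, \quad \mbox{ and } \quad \omega^{[2]}(n) := 0 \ \mbox{ if $n$ is not a square}.
\]
We use two properties of this construction, both immediate in characteristic $2$. For $p \in S_j$, $P \in S_{2j}$, and any derivation $D$ of $K$, acting on polynomials through their coefficients,
\begin{equation}\label{eq:square}
\omega^{[2]}(p^2) = \omega(p)^2 \quad \mbox{ and } \quad D\big(\omega^{[2]}(P)\big) = \omega^{[2]}(DP).
\end{equation}

\begin{theorem}[{\cite[Theorem~1.1]{KLS}}]\label{thm:parseval}
For a manifold $\Delta$ and every $p \in S_d$, we have
\[
\deg(p) = \deg^{[2]}(p \, \theta_1 \cdots \theta_d).
\]
\end{theorem}

\noindent This is the characteristic $2$ case of the cited theorem, which is stated there for monomials $p$; both sides are $K$-linear in $p$. It is equivalent to a differential identity conjectured in \cite{PP} and proved in \cite[Theorem~4.1]{KX}. An identity of the same shape, for lattice polytopes, appeared earlier in \cite{APPS}.

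\section{A quadratic identity for stresses}\label{sec:stress}

In this section, we attach to a manifold $\Delta$ a graded algebra with Hilbert function $\widetilde g(\Delta)$, and we show that each relation in this algebra gives rise to a quadratic identity. The notation is that of Section~\ref{ss:degree}. A \emph{stress of degree $j$} on $\Delta$ is a linear functional on $A(\Delta)_j$, which we also view as a functional on $S_j$. On a homology sphere, every stress has the form $p \mapsto \deg(up)$. On a manifold, this holds near each vertex.

\begin{lemma}\label{lem:localdual}
Let $\omega$ be a stress of degree $j$, with $1 \leq j \leq d$, and let $w$ be a vertex. Then there is $u \in S_{d-j}$ such that $\omega(p) = \deg(up)$ for all $p \in S_j$ divisible by $x_w$.
\end{lemma}

\begin{proof}
The functionals $p \mapsto \omega(x_w p)$ and $p \mapsto \deg(x_w p)$ both factor through $K[\Star(w)]/(\theta_1, \ldots, \theta_d)$. The closed star of $w$ is a cone over a homology sphere of dimension $d-2$, so this algebra is Gorenstein with socle in degree $d-1$. The second functional is nonzero on the socle, and the claim follows from Gorenstein duality.
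\end{proof}

Let $1 \leq i \leq d/2$. We consider pairs consisting of a polynomial $q \in S_i$ and a stress $\omega$ of degree $d-i+1$ such that
\begin{equation}\label{eq:relation}
\omega(\theta_0 \, p) = \deg(qp) \quad \mbox{ for all } p \in S_{d-i}.
\end{equation}

\begin{proposition}\label{prop:identity}
If $q$ and $\omega$ satisfy \eqref{eq:relation}, then
\[
\omega^{[2]}(p \, \theta_0 \theta_1 \cdots \theta_d) = \omega(pq) \quad \mbox{ for all } p \in S_{d-2i+1}.
\]
\end{proposition}

\begin{proof}
By linearity, we may assume that $p$ is a monomial. It has positive degree, so it is divisible by some $x_w$. Choose $u \in S_{i-1}$ as in Lemma~\ref{lem:localdual}. Using that lemma, then \eqref{eq:relation}, then the lemma again, and finally Theorem~\ref{thm:parseval}, we find
\[
\omega(pq) = \deg(upq) = \omega(\theta_0 \, up) = \deg(u^2 p \, \theta_0) = \deg^{[2]}(u^2 P), \quad \mbox{ where } \ P := p \, \theta_0 \theta_1 \cdots \theta_d.
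\]
Write $P_n$ for the coefficient of a monomial $n$ in $P$. Since $u^2$ is a linear combination of square monomials, \eqref{eq:square} gives
\[
\deg^{[2]}(u^2P) = \sum_m P_{m^2} \deg(um)^2,
\]
where $m$ runs over the monomials of degree $d-i+1$. If $P_{m^2} \neq 0$, then $x_w$ divides $m$, and so $\deg(um) = \omega(m)$. The sum is therefore $\omega^{[2]}(P)$.
\end{proof}

\begin{definition}
For $1 \leq i \leq d/2$, let $J(\Delta)_i$ be the space of $q \in S_i$ for which there is a stress $\omega$ satisfying \eqref{eq:relation}. Set $J(\Delta)_0 := 0$, and $J(\Delta)_i := S_i$ for $i > d/2$.
\end{definition}

\noindent The sum $J(\Delta)$ of these spaces is an ideal, as one sees by replacing $q$ and $\omega$ with $x_w q$ and $p \mapsto \omega(x_w p)$. It contains $I_\Delta$ and $\theta_1, \ldots, \theta_d$, by taking $\omega = 0$. It contains $\theta_0$, by taking $\omega = \deg$. If $\Delta$ is a homology sphere, then Gorenstein duality gives
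\begin{equation}\label{eq:sphereJ}
J(\Delta) = I_\Delta + (\theta_0, \ldots, \theta_d) + S_{> d/2}.
\end{equation}

The next statement is a form of the known $g$-theorem for manifolds; compare \cite{MN, APP, KX}. We include the short proof.

\begin{proposition}\label{prop:hilbert}
For $0 \leq i \leq d/2$, we have $\dim (S/J(\Delta))_i = \widetilde g_i(\Delta)$.
\end{proposition}

\begin{proof}
We may assume that $i \geq 1$ and that $K$ is generated over $\F_2$ by the coefficients of $\theta_0, \ldots, \theta_d$. Let $E$ be the space of functionals on $S_{d-i}$ of the form $p \mapsto \deg(qp)$. It has dimension $r_i(\Delta)$. For a stress $\omega$ of degree $d-i+1$, the functional $p \mapsto \omega(\theta_0 p)$ lies in $E$, by Lemma~\ref{lem:localdual}. We obtain a linear map $A(\Delta)_{d-i+1}^* \to E$ whose cokernel is $(S/J(\Delta))_i$.

This map is injective. Indeed, if $\omega$ is in the kernel, then Proposition~\ref{prop:identity} with $q = 0$ gives $\omega^{[2]}(p \, \theta_0 \cdots \theta_d) = 0$ for every monomial $p$. The derivation $\partial/\partial a_{k,w}$ replaces the factor $\theta_k$ by $x_w$. Applying one such derivation for each $0 \leq k \leq d$, and using \eqref{eq:square}, we see that $\omega^{[2]}$ vanishes on all monomials. Hence $\omega = 0$.

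By Theorem~\ref{thm:NS} and Poincar\'e duality,
\[
\dim A(\Delta)_{d-i+1} = r_{i-1}(\Delta) + \binom{d}{i-1} \beta_{i-1} = h_{i-1}(\Delta) + \binom{d}{i-1} b_i;
\]
for $i = 1$, all three expressions equal $1$. Subtracting this from $r_i(\Delta) = h_i(\Delta) - \binom{d}{i} b_i$ gives $\widetilde g_i(\Delta)$.
\end{proof}

\section{Degeneration along a simplicial map}\label{sec:degeneration}

In this section, we prove all of the inequalities stated in the introduction. Let $f \colon \Delta' \to \Delta$ be a simplicial map of odd degree between manifolds with vertex sets $W'$ and $W$. It is surjective on vertices. Choose one preimage of each $w \in W$, and call the remaining vertices of $\Delta'$ \emph{new}.

Take independent variables $\eps$, $a_{i,w}$, and $c_{i,v}$, where $0 \leq i \leq d$, $w \in W$, and $v$ is a new vertex. Let
\[
K := \F_2(a_{i,w}, c_{i,v}) \quad \mbox{ and } \quad K' := K(\eps).
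\]
Let $\val$ be the $\eps$-adic valuation on $K'$, with valuation ring $\cO$ and residue field $K$. We apply the constructions of the previous sections to $\Delta$ over $K$, with coefficients $a_{i,w}$. We apply them to $\Delta'$ over $K'$, with the algebraically independent coefficients
\[
a'_{i,v} := \begin{cases} a_{i,f(v)} + \eps \, c_{i,v} & \mbox{if $v$ is new,} \\ a_{i,f(v)} & \mbox{otherwise.} \end{cases}
\]
We write $S'$, $\theta'_i$, and $\deg'$ for the resulting objects. The linear forms
\[
y_w := \sum_{f(v) = w} x_v \ \ \mbox{ for } w \in W, \quad \quad \xi_v := \eps \, x_v \ \ \mbox{ for $v$ new}
\]
are a basis of $S'_1$, and in this basis
\begin{equation}\label{eq:theta}
\theta'_i = \sum_{w \in W} a_{i,w} \, y_w + \sum_{v \ \mathrm{new}} c_{i,v} \, \xi_v.
\end{equation}
Let $\Lambda := \cO[y, \xi] \subset S'$. Let $\pi \colon \Lambda \to S$ be the surjection of $K$-algebras that reduces coefficients modulo $\eps$ and sends $\xi_v \mapsto 0$ and $y_w \mapsto x_w$. Then $\pi(\theta'_i) = \theta_i$. Since $f$ is simplicial, we also have
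\begin{equation}\label{eq:nonface}
y^F := \prod_{w \in F} y_w \in I_{\Delta'} \quad \mbox{ whenever } F \notin \Delta.
\end{equation}

The following estimate is the heart of the paper. We stress that $\omega^{[2]}$ is still defined by means of the monomials in the original variables $x_v$.

\begin{lemma}\label{lem:bounded}
Let $\omega$ be a stress of degree $j$ on $\Delta'$. Let $T \subset \{0, \ldots, d\}$, with $j \leq |T| \leq 2j$, and let $q \in \Lambda_{|T|-j}$. Suppose that
\begin{equation}\label{eq:hypothesis}
\omega^{[2]}\Big(p \prod_{i \in T} \theta'_i\Big) = \omega(pq) \quad \mbox{ for all } p \in S'_{2j - |T|}.
\end{equation}
Then $\omega(\Lambda_j) \subset \cO$, and there is a stress $\overline \omega$ of degree $j$ on $\Delta$ such that $\omega(p) \equiv \overline \omega(\pi(p)) \pmod{\eps}$ for all $p \in \Lambda_j$.
\end{lemma}

\begin{proof}
We may assume that $\omega \neq 0$. Let $\nu$ be the minimum of $\val \omega(m)$, where $m$ runs over the monomials of degree $j$ in $y$ and $\xi$. Then $\omega(\Lambda_j) \subset \eps^\nu \cO$. We claim that
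\begin{equation}\label{eq:estimate}
\val \omega^{[2]}(n) \geq \nu \quad \mbox{ for every monomial $n$ of degree $2j$ in $y$ and $\xi$.}
\end{equation}
To see this, write $n = p \prod_{i \in T} z_i$, where $p$ is a monomial in $y$ and $\xi$, and each $z_i$ is one of the variables $y_w$ or $\xi_v$. Let $D_i$ be $\partial/\partial a_{i,w}$ if $z_i = y_w$, and $\partial/\partial c_{i,v}$ if $z_i = \xi_v$. These derivations of $K'$ kill $\eps$ and preserve $\cO$, so they preserve $\eps^\nu \cO$. Acting on coefficients, they kill every $y_w$ and $\xi_v$. By \eqref{eq:theta}, we have $D_i \theta'_i = z_i$, and $D_i \theta'_k = 0$ for $k \neq i$. Applying $\prod_{i \in T} D_i$ to \eqref{eq:hypothesis} and using \eqref{eq:square}, we obtain
\[
\omega^{[2]}(n) = \Big( \prod_{i \in T} D_i \Big) \big(\omega(pq)\big).
\]
The right side lies in $\eps^\nu \cO$, because $pq \in \Lambda_j$. This proves \eqref{eq:estimate}.

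Choose a monomial $m$ with $\val \omega(m) = \nu$, and take $n = m^2$. Then \eqref{eq:square} and \eqref{eq:estimate} give $2\nu \geq \nu$. Hence $\nu \geq 0$, that is, $\omega(\Lambda_j) \subset \cO$.

Next, let $m = \xi_v m_1$ be a monomial of degree $j$ in $y$ and $\xi$ that is divisible by $\xi_v$, and take $n = \xi_v \, y_{f(v)} \, m_1^2$. We have
\[
n = \eps^{-1} m^2 + \eps \sum_{\substack{f(v') = f(v) \\ v' \neq v}} x_v x_{v'} m_1^2.
\]
No square monomial in the $x$ variables occurs in the sum. Therefore $\omega^{[2]}(n) = \eps^{-1} \omega(m)^2$, and \eqref{eq:estimate} shows that $\val \omega(m) > 0$.

It follows that the reduction of $\omega|_{\Lambda_j}$ modulo $\eps$ vanishes on the kernel of $\pi$, and so it defines a functional $\overline \omega$ on $S_j$. This functional kills the multiples of $\theta_i = \pi(\theta'_i)$ for $1 \leq i \leq d$, and it kills $(I_\Delta)_j$ by \eqref{eq:nonface}. Thus it is a stress on $\Delta$.
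\end{proof}

\begin{proposition}\label{prop:degree}
For every $p \in \Lambda_d$, we have $\deg'(p) \in \cO$ and $\deg'(p) \equiv \deg(\pi(p)) \pmod{\eps}$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:parseval}, Lemma~\ref{lem:bounded} applies to $\omega = \deg'$, with $T = \{1, \ldots, d\}$ and $q = 1$. Since $A(\Delta)_d$ is one-dimensional, it is enough to compare $\overline \omega$ with $\deg$ on $x^F = \pi(y^F)$, for one facet $F$ of $\Delta$. Modulo $I_{\Delta'}$, the product $y^F$ is the sum of the $x^{F'}$ over the facets $F'$ of $\Delta'$ that map onto $F$. There is an odd number of these, and each satisfies $\deg'(x^{F'}) \equiv 1/[F] \pmod{\eps}$.
\end{proof}

\begin{example}
Let $\Delta'$ be the cycle with consecutive vertices $1,2,3,4$, and let $f$ send the new vertex $4$ to $3$. Write $[uv]$ for the $2 \times 2$ minors of the matrix $(a'_{i,v})$ with $i \in \{1,2\}$. Then $[34]$ vanishes to first order in $\eps$, and
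\[
\deg'(x_3^2) = \frac{[24]}{[23][34]} \quad \mbox{ and } \quad \deg'(x_4^2) = \frac{[13]}{[14][34]}
\]
both have simple poles. These poles cancel in $\deg'(y_3^2)$, while $\deg'(\xi_4^2) = \eps^2 \deg'(x_4^2)$ has a simple zero.
\end{example}

Let $\overline J \subset K[y,\xi]$ be the reduction modulo $\eps$ of $J(\Delta') \cap \Lambda$. In each degree, $J(\Delta') \cap \Lambda$ is a saturated submodule of a finite free module over the discrete valuation ring $\cO$, and hence is a direct summand. Thus
\[
G := K[y,\xi]/\overline J
\]
has the same Hilbert function as $S'/J(\Delta')$. Let $(\xi)$ denote the ideal generated by the $\xi_v$.

\begin{theorem}\label{thm:degeneration}
The map $\pi$ induces a surjection of graded $K$-algebras $G/(\xi) \to S/J(\Delta)$. If $\Delta$ is a homology sphere, then this surjection is an isomorphism.
\end{theorem}

\begin{proof}
We have $G/(\xi) \cong S/\pi(J(\Delta') \cap \Lambda)$. So we must show that $\pi(J(\Delta') \cap \Lambda) \subset J(\Delta)$, with equality when $\Delta$ is a homology sphere.

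The inclusion is clear in degree $0$ and in degrees greater than $d/2$. Let $1 \leq i \leq d/2$, and let $q \in J(\Delta')_i \cap \Lambda$. By definition, there is a stress $\omega$ of degree $d-i+1$ on $\Delta'$ such that
\[
\omega(\theta'_0 \, p) = \deg'(qp) \quad \mbox{ for all } p \in S'_{d-i}.
\]
By Proposition~\ref{prop:identity}, Lemma~\ref{lem:bounded} applies to $\omega$ and $q$, with $T = \{0, \ldots, d\}$. Take $p \in \Lambda_{d-i}$ and reduce the displayed equation modulo $\eps$. By Proposition~\ref{prop:degree}, the result is
\[
\overline \omega(\theta_0 \, \pi(p)) = \deg(\pi(q) \pi(p)).
\]
Since $\overline \omega$ is a stress on $\Delta$ and $\pi$ is surjective, this says that $\pi(q) \in J(\Delta)$.

Suppose now that $\Delta$ is a homology sphere. The ideal $J(\Delta') \cap \Lambda$ contains $\theta'_0, \ldots, \theta'_d$, the products in \eqref{eq:nonface}, and $\Lambda_{>d/2}$. By \eqref{eq:sphereJ}, their images generate $J(\Delta)$.
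\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifolds}]
By Proposition~\ref{prop:hilbert}, the algebras $G$ and $S/J(\Delta)$ have Hilbert functions $\widetilde g(\Delta')$ and $\widetilde g(\Delta)$. By Theorem~\ref{thm:degeneration}, the first surjects onto the second.
\end{proof}

\begin{proof}[Proof that $(1)$ implies $(3)$ in Theorem~\ref{thm:pairs}]
Use the graded reverse lexicographic order on $K[y,\xi]$, with the $\xi_v$ as the last variables. If the initial term of a homogeneous polynomial lies in $(\xi)$, then so does the whole polynomial. Hence
\[
\init(\overline J + (\xi)) = \init(\overline J) + (\xi).
\]
The monomials outside $\init(\overline J)$ form a multicomplex, and they are a basis for $G$. By the displayed equality, those that involve only the $y_w$ are a basis for $G/(\xi)$. By Proposition~\ref{prop:hilbert} and Theorem~\ref{thm:degeneration}, these two algebras have Hilbert functions $g(\Delta')$ and $g(\Delta)$.
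\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subdivision}]
The complexes $\Delta'$ and $\Delta$ are homeomorphic, so $\Delta'$ is a manifold with the same Betti numbers as $\Delta$. Lemma~\ref{lem:sperner} provides a simplicial map $\Delta' \to \Delta$ of odd degree. Let $\delta_j := h_j(\Delta') - h_j(\Delta)$. By Theorem~\ref{thm:NS}, we have $\delta_j = r_j(\Delta') - r_j(\Delta)$, and hence $\delta_j = \delta_{d-j}$. Moreover, $\delta_0 = 0$, and Theorem~\ref{thm:manifolds} gives
\[
\delta_i - \delta_{i-1} = \widetilde g_i(\Delta') - \widetilde g_i(\Delta) \geq 0 \quad \mbox{ for } 1 \leq i \leq d/2.
\]
The statement about spheres follows from the implication just proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
When $\Gamma'$ subdivides $\Gamma$, the map is given by Lemma~\ref{lem:sperner}. We may assume that the simplex has at least two vertices. Attach a cone over the common boundary to $\Gamma$ and to $\Gamma'$, obtaining spheres $\Delta$ and $\Delta'$, and extend the map by fixing the apex. Each facet of $\Delta$ that contains the apex is the image of exactly one facet of $\Delta'$, so the extension has odd degree. By \eqref{eq:localh},
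\[
\ell(\Gamma') - \ell(\Gamma) = h(\Gamma') - h(\Gamma) = h(\Delta') - h(\Delta).
\]
The right side is symmetric and begins with $0$. By Theorem~\ref{thm:manifolds}, it is weakly increasing up to the middle.
\end{proof}

\section{Construction of pairs of spheres}

In this section, we complete the proof of Theorem~\ref{thm:pairs}. It is clear that $(2)$ implies $(1)$, so it remains to realize each $M$-pair by a map of degree one. We use a two-sided variant of the balls of Billera--Lee and Kalai \cite{BL, Kalai}. In their construction, a monomial records how far certain pairs of consecutive integers have been moved to the right. For us, the variables $y_i$ move pairs to the right and the variables $\xi_i$ move pairs to the left.

Set $y_0 := 1$ and $\xi_0 := 1$. Say that a multicomplex in $y_1, \ldots, y_n, \xi_1, \ldots, \xi_r$ is \emph{bishifted} if it is closed under replacing a factor $y_i$ by $y_{i-1}$, and under replacing a factor $\xi_i$ by $\xi_{i-1}$, for all $i \geq 1$. The following lemma is an instance of colored compression, as in \cite{BFS}.

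\begin{lemma}\label{lem:compress}
For every multicomplex in $y$ and $\xi$, there is a bishifted multicomplex with the same number of monomials in each bidegree.
\end{lemma}

\begin{proof}
Order the monomials of a given degree in $y$ as follows: at the last variable whose exponents differ, the monomial with the smaller exponent comes first. The \emph{compression} of a multicomplex in $y$ is the union of the initial segments that have the same sizes as its homogeneous parts. By Macaulay's theorem \cite[Section~II.2]{Stanley96}, this is again a multicomplex. It is closed under replacing $y_i$ by $y_{i-1}$, and compression preserves inclusions.

Given a multicomplex $\cM'$ in $y$ and $\xi$, compress each of the nonempty sets $\{ y^\alpha : y^\alpha \xi^\beta \in \cM' \}$. The result is a multicomplex with the same number of monomials in each bidegree. The same holds with the roles of $y$ and $\xi$ exchanged. Consider the sum, over all $y^\alpha \xi^\beta \in \cM'$, of the positions of $y^\alpha$ and $\xi^\beta$ in their respective orders. It decreases whenever one of the two operations changes $\cM'$. After finitely many steps we therefore reach a multicomplex fixed by both operations, and it is bishifted.
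\end{proof}

Let $e := \lfloor d/2 \rfloor$. We identify the monomials of degree at most $e$ in $y$ and $\xi$ with the weakly increasing sequences $\lambda = (\lambda_1, \ldots, \lambda_e)$ of integers between $-r$ and $n$. An entry $i > 0$ stands for a factor $y_i$, an entry $-i < 0$ stands for a factor $\xi_i$, and the remaining entries are zero. Define
\[
F_\lambda := \bigcup_{s=1}^{e} \{ 2s - 1 + \lambda_s, \ 2s + \lambda_s \} \subset \Z.
\]
This is a disjoint union of $e$ pairs of consecutive integers. By Gale's evenness condition, all of the $F_\lambda$ are facets of one cyclic polytope of dimension $2e$. In particular, a set of size $2e-1$ is contained in at most two of them.

\begin{lemma}\label{lem:shelling}
Let $\cM$ be a bishifted multicomplex of monomials of degree at most $e$, and let $C(\cM)$ be the simplicial complex with facets $F_\lambda$, for $\lambda \in \cM$. Then $C(\cM)$ is a PL ball, and $h_i(C(\cM))$ is the number of monomials of degree $i$ in $\cM$.
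\end{lemma}

\begin{proof}
Order the facets so that $\sum_s |\lambda_s|$ is weakly increasing. We show that this is a shelling with restriction faces
\[
R_\lambda := \{ 2s + \lambda_s : \lambda_s > 0 \} \cup \{ 2s - 1 + \lambda_s : \lambda_s < 0 \}.
\]

First, we check that $F_\lambda \smallsetminus \{v\}$ lies in an earlier facet for each $v \in R_\lambda$. Suppose that $v = 2s + \lambda_s$ with $\lambda_s > 0$, and let $s'$ be the least index with $\lambda_{s'} = \lambda_s$. Subtracting $1$ from each of $\lambda_{s'}, \ldots, \lambda_s$ gives an earlier sequence $\mu$, which is in $\cM$ because $\cM$ is bishifted. The pairs indexed by $s', \ldots, s$ form an interval ending at $v$, and passing to $F_\mu$ moves this interval one step to the left. So $F_\lambda \smallsetminus \{v\} \subset F_\mu$. The case $\lambda_s < 0$ is symmetric.

Second, we check that $R_\lambda$ lies in no earlier facet. Suppose that $R_\lambda \subset F_\mu$, and let $\lambda_s > 0$. The elements $2k + \lambda_k$, for $s \leq k \leq e$, belong to $R_\lambda$. No two of them are consecutive, so they lie in distinct pairs of $F_\mu$. Hence $2s + \lambda_s$ lies in one of the first $s$ pairs of $F_\mu$, and $\mu_s \geq \lambda_s$. Symmetrically, $\mu_s \leq \lambda_s$ whenever $\lambda_s < 0$. Therefore either $\mu = \lambda$ or $\sum_s |\mu_s| > \sum_s |\lambda_s|$.

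The size of $R_\lambda$ is the degree of the monomial $\lambda$, which gives the formula for the $h$-vector. A shellable complex in which each ridge lies in at most two facets is a PL ball or a PL sphere \cite{DK}. Since $h_{2e} = 0$, ours is a ball.
\end{proof}

\begin{proof}[Proof that $(3)$ implies $(2)$ in Theorem~\ref{thm:pairs}]
Let $\cM'$ be a multicomplex exhibiting $(g,g')$ as an $M$-pair. We may discard its monomials of degree greater than $e$ and, by Lemma~\ref{lem:compress}, assume that it is bishifted. Let $\cM \subset \cM'$ consist of the monomials in $y$ alone, that is, of the sequences with no negative entry. It is also bishifted.

Let $Q$ be a set of $d + 1 - 2e$ additional vertices, and form the joins
\[
B := C(\cM) * 2^Q \quad \subset \quad B' := C(\cM') * 2^Q.
\]
By Lemma~\ref{lem:shelling}, these are PL balls of dimension $d$ whose $h$-vectors are $g$ and $g'$, followed by zeros. The boundary of a $d$-dimensional ball satisfies $g_i(\partial B) = h_i(B) - h_{d+1-i}(B)$; see \cite{BL}. Since $d + 1 - i > e$ for $i \leq e$, the PL spheres $\Delta := \partial B$ and $\Delta' := \partial B'$ have $g$-vectors $g$ and $g'$.

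Let $f$ fix $Q$ and send each integer $v$ to $\max(v,1)$. Then $f$ is the identity on $B$. We claim that $f$ maps every other facet of $B'$ into $\partial B$. Suppose that $\lambda \in \cM'$ has exactly $k \geq 1$ negative entries, and set
\[
\lambda^+ := (0, \ldots, 0, \lambda_{k+1}, \ldots, \lambda_e) \in \cM, \quad \quad \mu := (-1, \ldots, -1, \lambda_{k+1}, \ldots, \lambda_e) \notin \cM.
\]
The first $k$ pairs of $F_\lambda$ consist of integers less than $2k$, so
\[
f(F_\lambda) \subset F_{\lambda^+} \smallsetminus \{2k\}.
\]
This ridge lies in $F_{\lambda^+}$ and in $F_\mu$, and hence in exactly one facet of $C(\cM)$. Therefore $f(F_\lambda \cup Q)$ is a face of $\partial C(\cM) * 2^Q \subset \partial B$, as claimed.

A boundary ridge of $B'$ either lies in a facet outside $B$, or is itself a boundary ridge of $B$. In both cases its image is in $\partial B$. Thus $f$ is a simplicial map of pairs $(B', \partial B') \to (B, \partial B)$. Each facet of $B$ is the image of exactly one facet of $B'$, so this map has degree one for suitable orientations. The same is then true of its restriction $\Delta' \to \Delta$.
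\end{proof}

\end{document}
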